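# Counting conical metrics: the accessory parameter problem in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of classes of spherical metrics with prescribed conical singularities on a compact Riemann surface is bounded independently of the conformal structure and of the positions of the singularities. On a fixed surface it grows at most polynomially in the angles. Both bounds extend to Toda systems, and more generally to opers with unitary monodromy for any simple group. We also prove that opers with real monodromy form a discrete set for every simple group, and we determine the order of growth of their number for $SL_N$.

## 1. Introduction

Let $X$ be a compact Riemann surface of genus $g$, and let $D\subset X$ consist of $n$ points, with $2g-2+n>0$. By theorems of Picard and Heins, there is at most one conformal metric of curvature $-1$ with given cone angles $2\pi\vartheta_p$, $p\in D$. Kraus, Roth and Sugawa [KRS] computed it for three points on the sphere, where the angles determine the Schwarzian of the metric. In general the Schwarzian contains $3g-3+n$ *accessory parameters*. They must be chosen so that the monodromy of a Fuchsian equation lies in a real form of $PGL_2(\mathbb C)$.

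In curvature $+1$ uniqueness fails. Call two such metrics equivalent if their developing maps differ by a Möbius transformation. A class is a single metric unless the monodromy is co-axial. Let $\mathcal N(X,D,\vartheta)$ be the number of classes. Eremenko [E2, Conjecture 1 and Question 1] conjectured that $\mathcal N$ is finite and asked how large it is.

He proved finiteness for four points on the sphere [E1]. Tan [T] recently proved it in general, and obtained bounds that are uniform over compact families of smooth curves with fixed angles. We prove:

**Theorem A.**
1. If $\max\vartheta_p\le\Theta$, then $\mathcal N(X,D,\vartheta)\le C(g,n,\Theta)$.
2. For all angles, $\mathcal N(X,D,\vartheta)\le C(X,D)\,(1+\max\vartheta_p)^{6g-6+2n}$.

No genericity or non-bubbling condition is imposed.

The accessory parameter problem makes sense for any complex simple group $G$ of adjoint type, with Fuchsian equations replaced by *$G$-opers* having regular singularities on $D$ (see §2). For $G=PGL_N$ these are the Fuchsian equations of order $N$ in normal form. The local exponents are encoded by residues $r$, and $\langle r\rangle$ denotes their size. For fixed $r$ there are
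$$d=(g-1)\dim G+\tfrac n2(\dim G-\operatorname{rank}G)$$
accessory parameters. An oper is *unitary* if its monodromy is conjugate into the compact form of $G$.

**Theorem B.** The number of unitary $G$-opers on $(X,D)$ with residues $r$ is
1. at most $C(G,g,n,\Theta)$ if $\langle r\rangle\le\Theta$;
2. at most $C(G,X,D)\,(1+\langle r\rangle)^{2d}$.

Theorem A is the case $G=PGL_2$, by [E2, §4]. For $G=PGL_N$, Theorem B applies to the Toda system
$$\Delta u_i+\sum_j a_{ij}e^{u_j}=0\quad\text{on }X\setminus D,$$
where $(a_{ij})$ is the Cartan matrix of $SU(N)$ and the $e^{u_i}|dz|^2$ are conformal metrics with prescribed cone angles on $D$. Solutions come from multivalued holomorphic curves in $\mathbb P^{N-1}$ with unitary monodromy. Their components solve a Fuchsian equation whose exponents are determined by the angles [LWY, MSSX]. So the solutions, up to projective equivalence of these curves, are finite in number and satisfy both bounds. To my knowledge, even finiteness is new for $N\ge3$.

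An oper is *real* if its monodromy is conjugate to its complex conjugate. Real opers form the conjectural spectrum in the analytic Langlands correspondence. Etingof, Frenkel and Kazhdan [EFK, Conjecture 1.11(1)] conjectured that they form a discrete set. This was proved by Faltings [F] in rank two, by Wakabayashi [Wk] for a special class of opers, and by Dimakis and Wentworth [DW] for $SL_N$; see also Baba [B]. We prove it for every $G$, with singularities allowed, and we count. The notation in the next statement is defined in §2.

**Theorem C.**
1. For all $r$ and $T\ge1$, at most $C(G,X,D)\,T^{2d}$ opers $q$ with residues $r$ and size $\langle q\rangle\le T$ are real or have monodromy in a real form of $G$. In particular, these opers form a closed discrete set.
2. Let $G=PGL_N$ and $D=\emptyset$. For every nonempty open subset $\Omega$ of the Hitchin base and all large $T$, the set $q^0+T\cdot\Omega$ contains at least $c_\Omega T^{2d}$ real opers, with $c_\Omega>0$. They are real also as $SL_N$-opers.

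Thus the number of real $SL_N$-opers of size at most $T$ has exact order $T^{2(N^2-1)(g-1)}$. For $N=2$, a lower bound of this order follows from grafting [Go, D1].

Our constants are not effective, and we do not obtain a single bound that is both uniform and polynomial. The exponent in Theorem A(2) may not be optimal. In genus zero it cannot be lowered below half its value: for angles $(\frac12,\frac12,\frac12,m_4,\dots,m_n)$ with integers $m_j$ and generic points, $\mathcal N=m_4\cdots m_n$ (Eremenko–Tarasov; see [E2, Theorem 10]).

**Method.** We show that the leading part of a large oper is determined by its character, even when the character is known only up to a superexponentially small error (§3). This confines the approximate solutions of the complexified reality equations near a totally real subspace, which gives a Bézout inequality (§4). A normal form at nodes and o-minimality give uniformity (§5). Real opers are constructed in §6.

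Several ideas come from earlier work. Tan [T] uses totally real limiting directions to prove discreteness in rank two. Ultralimits of holonomy appear in [D2, KNPS]. Lemma 4.1 is a Chern–Levine–Nirenberg estimate in the spirit of Sibony [S]. The view of reality as a Bohr–Sommerfeld condition goes back to Teschner [Te].

## 2. Opers

Fix Chevalley generators of $\mathfrak g=\mathfrak n_-\oplus\mathfrak t\oplus\mathfrak n$. They determine the split conjugation $a\mapsto\bar a$ of $G$ and the compact form $G_c=\{a:a^*a=1\}$, where $*$ exchanges $\mathfrak n$ and $\mathfrak n_-$. Let $\mathsf f$ be the sum of the negative generators. Choose $\mathsf h\in\mathfrak t$ and $\mathsf e\in\mathfrak n$ with
$$[\mathsf h,\mathsf e]=\mathsf e,\qquad[\mathsf h,\mathsf f]=-\mathsf f,\qquad[\mathsf e,\mathsf f]=2\mathsf h.$$
The centralizer of $\mathsf e$ has a basis $\mathsf e_1=\mathsf e,\dots,\mathsf e_\ell$ with $[\mathsf h,\mathsf e_i]=(d_i-1)\mathsf e_i$ and $d_i\ge2$. By Kostant's theorem, the invariant polynomials separate the points of $\mathsf f+\bigoplus\mathbb C\mathsf e_i$.

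Put $L=K_X(D)$. A *frame* is a vector field $\xi$ that locally generates $L^{-1}$, such as $\partial_z$ off $D$ or $z\partial_z$ at a point of $D$. An oper $q$ (see [BD]) assigns to each frame a system
$$\xi Y=\Big(\mathsf f+\sum q_i\mathsf e_i\Big)Y,\qquad q_i\text{ holomorphic}.$$
The systems for $\xi$ and $\tilde\xi=u\xi$ are related by
$$\begin{gathered}\tilde Y=\exp\big(-\tfrac12(\xi u)\mathsf e\big)\,u^{\mathsf h}\,Y,\\ \tilde q_1=u^2q_1+\tfrac14(\xi u)^2-\tfrac12u\,\xi^2u,\qquad \tilde q_i=u^{d_i}q_i\quad(i>1).\end{gathered}\tag{2.1}$$
The *residues* are $r_{p,i}=q_i(p)$, computed in the frame $z\partial_z$ at $p\in D$. For $PGL_2$ the system is $\xi^2y=q_1y$, and a cone angle $2\pi\vartheta$ gives the residue $\vartheta^2/4$.

Opers form an affine space over the Hitchin base $\mathcal B=\bigoplus H^0(L^{d_i})$. Since $H^1(L^k(-D))=0$ for $k\ge2$, all residues occur. Opers with given residues form an affine space over $\mathcal B_0=\bigoplus H^0(L^{d_i}(-D))$, which has dimension $d$.

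Fix norms on the summands of $\mathcal B$ and an oper $q^0$ with zero residues. Put
$$T\cdot b=(T^{d_i}b_i),\quad\langle b\rangle=\max\|b_i\|^{1/d_i},\quad\langle q\rangle=\langle q-q^0\rangle,\quad\langle r\rangle=\max|r_{p,i}|^{1/d_i}.$$
For $q=q^0+T\cdot b$ and $T\ge1$, the substitution $Y=T^{\mathsf h}Z$ gives
$$\xi Z=T\Big(\Phi_b+\sum T^{-d_i}q^0_i\mathsf e_i\Big)Z,\qquad\Phi_b=\mathsf f+\sum b_i\mathsf e_i.\tag{2.2}$$
The transition functions for $Z$ are $\exp(-\frac{\xi u}{2T}\mathsf e)u^{\mathsf h}$. They and their inverses are locally bounded, uniformly in $T$.

Let $\tilde X$ be the universal cover of $X\setminus D$, with deck group $\Gamma$. Normalize $Z=1$ at a base point and define the monodromy by $Z(\gamma x)=Z(x)\rho_{T,b}(\gamma)^{-1}$. It is holomorphic in $b$. By Gronwall's inequality, for bounded $b$ and in any representation of $G$,
$$\|Z(x)^{\pm1}\|\le e^{C_xT},\qquad\|\rho_{T,b}(\gamma)\|\le e^{C_\gamma T}.\tag{2.3}$$

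Choose $k$ generators of $\Gamma$, and finitely many generators of $\mathbb C[G^k]^G$ defined over $\mathbb R$. Evaluating the latter on the monodromy gives the *character* $\chi(q)\in\mathbb C^m$. The trace of any element of $\Gamma$ in any representation of $G$ is a polynomial in $\chi(q)$.

A diagram automorphism $\theta$ fixes $\mathsf e,\mathsf h,\mathsf f$. It therefore acts on opers and residues, compatibly with monodromy, and $\langle\theta q\rangle\le C(1+\langle q\rangle)$. Suppose the monodromy of $q$ is fixed by an antiholomorphic involution $\sigma$. The automorphism $a\mapsto\overline{\sigma(a)}$ is inner up to one of the finitely many $\theta$, so
$$\chi(\theta q)=\overline{\chi(q)}.\tag{2.4}$$
Real opers satisfy (2.4) with $\theta=1$.

## 3. Asymptotic rigidity

**Proposition 3.1.** Let $T_j\to\infty$, and let $b_j\to b$ and $b_j'\to b'$ in $\mathcal B$, with $b,b'\in\mathcal B_0$. Put $q_j=q^0+T_j\cdot b_j$ and $q_j'=q^0+T_j\cdot b_j'$.

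(a) If $|\chi(q_j')-\overline{\chi(q_j)}|^{1/T_j}\to0$, then $b=b'$.

(b) If all $q_j$ are unitary, then $b=0$.

Fix a nonprincipal ultrafilter $\omega$. For a complex sequence $a=(a_j)$ put $|a|=\lim_\omega|a_j|^{1/T_j}$. The sequences with $|a|<\infty$, modulo those with $|a|=0$, form a field $\mathbb K\supset\mathbb C$. Its absolute value is ultrametric and takes all positive real values. Complex conjugation is an isometric automorphism of $\mathbb K$.

### 3.1. WKB norms

Let $V$ be a finite-dimensional representation of $\Gamma$ over $\mathbb K$. A *WKB norm* on $V$ is a family of norms $\|\cdot\|_x$, indexed by the points $x\in\tilde X$ not lying over a finite set $S\supset D$, with three properties.

1. $\|\gamma v\|_{\gamma x}=\|v\|_x$.
2. Each such point lies in a disc $U$ for which there are a basis $v_a$ of $V$ and harmonic functions $\varphi_a$ with
$$\Big\|\sum c_av_a\Big\|_x=\max_a|c_a|e^{\varphi_a(x)}\qquad(x\in U).\tag{3.1}$$
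3. $\max_a|\nabla\varphi_a|=o(1/|z|)$ in a coordinate $z$ centered at any point of $S$.

The *spectrum* is the multiset of holomorphic forms $2\partial\varphi_a$. The induced norm on $\Lambda^kV$ satisfies (3.1) with the basis $v_I$ and the functions $\varphi_I=\sum_{a\in I}\varphi_a$.

**Lemma 3.2.** Let two families of norms on $V$ be given by (3.1) on a disc, with data $(v_a,\varphi_a)$ and $(v_a',\varphi_a')$. Let $m_k(x)$ be the operator norm of the identity of $\Lambda^kV$, from the first norm to the second. Then $\log m_k$ is subharmonic. If all $m_k$ are constant, the multisets $\{\partial\varphi_a\}$ and $\{\partial\varphi'_a\}$ coincide.

*Proof.* Write $v_a=\sum_b c_{ba}v_b'$. Then
$$\log m_k=\max_{|I|=|J|=k}\big(\log|\det c_{JI}|+\varphi_J'-\varphi_I\big),$$
which is subharmonic.

Rescale the bases so that all $\varphi_a,\varphi_a'$ vanish at the center. Perform Gaussian elimination on $c$, always using a pivot of maximal absolute value. After reordering the bases, we obtain $c=c_-\operatorname{diag}(p_a)c_+$. Here $|p_1|\ge|p_2|\ge\cdots$, and $c_\mp$ are lower and upper unitriangular with entries of absolute value at most $1$. So the leading $k\times k$ minor $p_1\cdots p_k$ is maximal among the $k\times k$ minors.

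If $m_k$ is constant, the harmonic function $\sum_{a\le k}(\varphi_a'-\varphi_a)$ therefore has a maximum at the center, and is constant. Take differences in $k$. ∎

In particular, the spectrum does not depend on the basis in (3.1).

**Lemma 3.3.** Two representations with WKB norms and equal traces have the same spectrum.

*Proof.* Enlarge $S$ so that it serves for both. We first make an observation. Let $u$ be a locally Lipschitz subharmonic function on the preimage of $X\setminus S$. Assume that every $u\circ\gamma-u$ is constant and that $|\nabla u|=o(1/|z|)$ at $S$. Then $\Delta u$ descends to a positive measure on $X\setminus S$. If $\psi_\varepsilon$ is a standard cutoff passing from $0$ to $1$ on the annuli $\varepsilon<|z|<2\varepsilon$, then
$$\int\psi_\varepsilon\,\Delta u=-\int\nabla\psi_\varepsilon\cdot\nabla u\to0.$$
So $u$ is harmonic. If $u$ is $\Gamma$-invariant, its singularities on $X$ are removable, and $u$ is constant.

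For two WKB norms on the *same* representation, apply this to $\log m_k$. Lemma 3.2 shows that their spectra agree.

Next let $W\subset V$ be invariant, of dimension $k$, and let $w=\sum w_Iv_I$ span $\Lambda^kW$. The observation applies to
$$u(x)=\log\|w\|_x=\max_I\big(\log|w_I|+\varphi_I(x)\big),$$
so $u$ is harmonic. By the maximum principle, an index $I$ attaining the maximum at one point of $U$ attains it throughout $U$. The space $W$ has a basis
$$\hat v_a=v_a+\sum_{b\notin I}c_{ba}v_b\quad(a\in I),\qquad c_{ba}=\pm w_{(I\setminus a)\cup b}/w_I.$$
Maximality of $I$ gives $|c_{ba}|e^{\varphi_b}\le e^{\varphi_a}$ on $U$. So replacing $v_a$ by $\hat v_a$ for $a\in I$ preserves (3.1). The induced norms on $W$ and $V/W$ are therefore WKB norms, and their spectra partition that of $V$.

It follows that the spectrum depends only on the composition factors. In characteristic zero these are determined by the traces. ∎

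### 3.2. The local estimate

**Lemma 3.4.** Let $A_j\to A$ be holomorphic matrix functions converging uniformly near $0$. Suppose that the distinct eigenvalues of $A$ are holomorphic functions $\lambda_a$ with pairwise different values. Then, on a smaller fixed disc, the system $Z'=T_jA_jZ$ has a fundamental solution of the form
$$P_j(z)\exp\Big(T_j\int_0^z\operatorname{diag}(\lambda_a)\Big),\qquad\|P_j(z)^{\pm1}\|\le e^{o(T_j)},$$
where eigenvalues are repeated according to multiplicity.

*Proof.* A fixed holomorphic change of basis makes $A$ block diagonal, with one block for each distinct eigenvalue. Its derivative contributes only $O(1/T_j)$ to $A_j$. We work on a small disc $|z|<2\delta$, with the supremum of the maximum row sum norm, and write $T=T_j$.

Split the coefficient matrix as $B+R$, its block diagonal and off-diagonal parts. There are constants $C$ and $\eta\le1/(8C)$ such that, if $\|B-A\|,\|R\|\le\eta$, the equation $[B,Q]=-R$ has a holomorphic off-diagonal solution with $\|Q\|\le C\|R\|$. The substitution $Z=(1+Q)\tilde Z$ turns $B+R$ into
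$$B+(1+Q)^{-1}(RQ-Q'/T).$$
Decrease the radius by $8C/T$. By Cauchy's estimate, the last term then has norm at most $\|R\|/2$.

As in Neishtadt's averaging method, repeat this step $\lfloor\delta T/(8C)\rfloor$ times. All corrections are dominated by a geometric series with first term $o(1)$. On $|z|<\delta$, a substitution $1+o(1)$ has now produced a coefficient $B_j+R_j$, where $B_j\to A$ is block diagonal and $\|R_j\|\le e^{-cT}$ with $c>0$.

Let $Z_1$ and $Z_0$ solve the systems with coefficients $T(B_j+R_j)$ and $TB_j$, with value $1$ at $0$. From $(Z_0^{-1}Z_1)'=TZ_0^{-1}R_jZ_1$ and Gronwall's inequality,
$$\|Z_1Z_0^{-1}-1\|\le T|z|\,e^{-cT+C'T|z|}.$$
This tends to zero on a smaller fixed disc.

Each block of $Z_0$ is $e^{T\int\lambda_a}$ times a solution of $y'=T(N(z)+o(1))y$, with $N(z)$ nilpotent. Given $\varepsilon>0$, every point has a neighborhood on which $\|N(z)\|<\varepsilon$ in a suitable constant norm. Covering a segment by finitely many such neighborhoods bounds $y^{\pm1}$ by $C_\varepsilon e^{2\varepsilon T|z|}$. ∎

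### 3.3. Proof of Proposition 3.1

Let $\pi:G\to GL_N$ be an irreducible representation. We may take it defined over $\mathbb R$. By (2.3), the monodromies of the $q_j$ define a representation of $\Gamma$ on $V=\mathbb K^N$. Put
$$\|v\|_x=\lim\nolimits_\omega|\pi(Z_j(x))v_j|^{1/T_j}.$$
This is equivariant and independent of the frame.

Let $S$ consist of $D$ and the finitely many points where the number of distinct eigenvalues of $\pi(\Phi_b)$ drops. Off $S$, Lemma 3.4 gives (3.1) with $\varphi_a=\operatorname{Re}\int\lambda_a$. Since $b\in\mathcal B_0$, the matrix $\pi(\Phi_b)$ in the frame $z\partial_z$ is nilpotent at each point of $D$. So the forms $\lambda_a$ are $o(1)\,dz/z$ there, and they are bounded at the other points of $S$. We have obtained a WKB norm whose spectrum consists of the eigenvalues of $\pi(\Phi_b)$.

In case (a), the complex conjugate representation carries the WKB norm $v\mapsto\|\bar v\|_x$, which has the same spectrum. Its traces equal, in $\mathbb K$, those of the representation defined by the $q_j'$. By Lemma 3.3 and continuity, $\pi(\Phi_b)$ and $\pi(\Phi_{b'})$ have the same eigenvalues everywhere, for every $\pi$.

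At a given point, conjugate the semisimple parts of $\Phi_b,\Phi_{b'}$ to $s,s'\in\mathfrak t$. Then $\exp(ts)$ and $\exp(ts')$ have equal traces in all representations, so they are conjugate under the Weyl group. Taking $t$ small shows that $s$ and $s'$ are conjugate. Kostant's theorem gives $b=b'$.

In case (b), unitary conjugates of the monodromies define a representation over $\mathbb K$ with the same traces as $V$. It has a constant WKB norm, whose spectrum is zero. So every $\pi(\Phi_b)$ is nilpotent, and $b=0$ as before. ∎

## 4. The polynomial bounds

Write $\zeta=x+iy\in\mathbb C^k$, and let $B_s$ be the open ball of radius $s$.

**Lemma 4.1.** Let $F:\mathbb C^k\to\mathbb C^m$ be holomorphic, $R=4^k$ and $M\ge1$. Suppose that $|F|\le e^M$ on $B_R$ and $|F|\ge e^{-M}$ on $B_R\cap\{|y|\ge1\}$. Then $F$ has at most $C_kM^k$ zeros in $B_1$.

*Proof.* The function $\phi=|y|^2-|x|^2$ is pluriharmonic. Let $Z$ be an irreducible component of $F^{-1}(0)\cap B_R$ that meets $B_1$. Then $\phi>-1$ somewhere on $Z$, while $\phi<2-|\zeta|^2$ everywhere on $Z$. So $\phi$ attains a maximum on $Z$ and is constant there. Hence $Z$ is compact, and is a point. The zeros in $B_1$ are therefore isolated.

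For $0<\varepsilon\le1$ let $u=\frac12\log(|F|^2+\varepsilon)-M-1$. This is smooth, plurisubharmonic and negative on $B_R$, and $|u|\le3M$ where $|y|\ge1$.

Let $\tau$ be smooth and convex, with $\tau=0$ on $(-\infty,0]$ and $\tau(1)=1$. For $1\le s\le R/4$ put
$$\psi=\sigma(|y|)\,\tau(s^2+1+\phi),$$
where $\sigma\geq 0$ is smooth, equals $1$ on $[0,s]$, and vanishes on $[2s,\infty)$. Then $\psi\ge0$ has compact support in $B_{4s}$, is at least $1$ on $B_s$, and is plurisubharmonic where $|y|<1$. Let $\beta=dd^c|\zeta|^2$ and $\Xi=(dd^cu)^{j-1}\wedge\beta^{k-j}$. Then
$$\int_{B_s}dd^cu\wedge\Xi\le\int\psi\,dd^cu\wedge\Xi=\int u\,dd^c\psi\wedge\Xi\le C_sM\int_{B_{4s}}\beta\wedge\Xi,$$
because $u\,dd^c\psi\wedge\Xi\le0$ where $|y|<1$. Applying this $k$ times gives $\int_{B_1}(dd^cu)^k\le C_kM^k$.

As $\varepsilon\to0$, these measures converge weakly on $B_1$ to $(dd^c\log|F|)^k$. With $dd^c=\frac i\pi\partial\bar\partial$, the limit has mass at least $1$ at each isolated zero [De, Chapter III]. ∎

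**Proof of Theorem C(1).** We may assume $d>0$. Choose a graded complement $\mathcal B_1$ of $\mathcal B_0$, and identify $\mathcal B_0$ with $\mathbb C^d$. For $\beta,\beta'\in\mathcal B_1$ define the entire map
$$F(z,w)=\chi\big(q^0+T\cdot(z+\beta)\big)-\overline{\chi\big(q^0+T\cdot(\bar w+\beta')\big)}.$$
In the coordinates $\zeta=(\frac{z+w}2,\frac{z-w}{2i})$, the subspace $w=\bar z$ is $\mathbb R^{2d}$.

We claim that there is $C_0$ such that $F$ satisfies the hypotheses of Lemma 4.1, with $k=2d$ and $M=C_0T$, whenever $T\ge C_0$ and $\langle\beta\rangle,\langle\beta'\rangle\le1/C_0$. The upper bound follows from (2.3). Suppose the lower bound fails for arbitrarily large $C_0$. We obtain $T_j\to\infty$, $\beta_j,\beta_j'\to0$, and points $(z_j,w_j)\to(z,w)$ with $w\ne\bar z$, at which $|F|^{1/T_j}\to0$. This contradicts Proposition 3.1(a).

Now consider pairs $(q,q')$ with given residues, with sizes at most $T_0$ where $T_0\geq1$, and with $\chi(q')=\overline{\chi(q)}$. Put $T=C_1T_0$ for a large constant $C_1$. The residues determine $\beta$ and $\beta'$, these are small, and the pairs correspond to distinct zeros of $F$ in $B_1$. So there are at most $CT_0^{2d}$ pairs. Apply this to the pairs $(q,\theta q)$ in (2.4). ∎

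**Proof of Theorem B(2).** By Theorem C(1), it suffices to show that unitary opers satisfy $\langle q\rangle\le C(1+\langle r\rangle)$. Otherwise there are unitary opers $q_j$ with $T_j=\langle q_j\rangle$ and $T_j/(1+\langle r_j\rangle)\to\infty$. The elements $b_j=T_j^{-1}\cdot(q_j-q^0)$ have size $1$, and their residues tend to zero. A subsequence converges to a nonzero element of $\mathcal B_0$, contradicting Proposition 3.1(b). ∎

## 5. The uniform bound

Suppose Theorem B(1) fails. Then there are $(X_j,D_j,r_j)$, with $\langle r_j\rangle\le\Theta$, for which the numbers of unitary opers tend to infinity. Each number is finite by Theorem B(2).

The Deligne–Mumford space is compact. After passing to a subsequence, the curves are fibers $X_{s_j}$, with $s_j\to0$, of the Kuranishi family $\mathcal X\to S$ of a stable pointed curve $X_0$ [ACG]. Here $S$ is a polydisc, and near each node the family has the form $xy=t(s)$.

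Let $\mathcal L$ be the relative dualizing sheaf twisted by the marked sections. Its dual is generated by the vertical fields $\partial_z$, $z\partial_z$ or $x\partial_x-y\partial_y$. So (2.1) defines opers on every fiber, and holomorphic families of opers.

Since $\mathcal L$ has positive degree on each component, $H^1(X_s,\mathcal L^k)=0$ for $k\ge2$. By Grauert's theorem, the direct image of $\mathcal L^k$ is free and commutes with base change, and $H^1(\mathcal X,\mathcal L^2)=0$. The last fact lets us patch local families of opers into a global family $q^0$. All opers on all fibers are therefore parametrized holomorphically as
$$q=q^0+\sum c_i\sigma_i,\qquad p=(s,c)\in S\times\mathbb C^{d'},$$
where the $\sigma_i$ restrict to a basis of $\bigoplus H^0(X_s,\mathcal L^{d_i})$ for every $s$.

### 5.1. The parameters stay bounded

**Lemma 5.1.** Let $U$ be a coordinate unit disc in any compact Riemann surface $X$. Suppose $v\in L^1(X)$ and $\Delta v$ is a measure of total variation at most $M$. Then $\|v-\kappa\|_{L^1(\frac12U)}\le CM$ for some constant $\kappa$, where $C$ is absolute.

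*Proof.* Let $\psi\in C_c^\infty(\frac12U)$ have mean zero and $|\psi|\le1$. Solve $\Delta\varphi=\psi$ on $X$, as an equation of 2-forms, with $\varphi$ of mean zero on $U$. By the Poincaré inequality on $U$,
$$\|\nabla\varphi\|^2_{L^2(X)}=-\int\psi\varphi\le C\|\nabla\varphi\|_{L^2(X)}.$$
Hence $\|\varphi\|_{L^2(U)}\le C$. Interior estimates give $|\varphi|\le C$ on $\frac34U$, and the maximum principle extends this to $X$. Thus $|\int v\psi|=|\int\varphi\,\Delta v|\le CM$, and duality finishes the proof. ∎

**Lemma 5.2.** The parameters $c$ of the unitary opers on $X_{s_j}$ with residues $r_j$ are bounded independently of $j$.

*Proof.* Suppose $|c_j|\to\infty$ along a subsequence. On each component of $X_0$ choose a coordinate disc avoiding the special points, and extend its coordinate to nearby fibers. For some large $k$, there is a section $\eta$ of $\mathcal L^k$ over $\mathcal X$ that has no zeros on these discs, after shrinking them.

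It suffices to show that, along a further subsequence, the coefficients of the opers are bounded on some open subset of each disc. Indeed, a limit of $c_j/|c_j|$ would then give a nonzero section on $X_0$ vanishing on every component.

Drop the index $j$. Choose a fundamental solution $Y$ with monodromy in $G_c$. Let $\pi$ be an irreducible representation with highest weight $\mu$, a $G_c$-invariant Hermitian norm, and a unit highest weight vector $v_\mu$. Put
$$y_\mu=\pi(Y)^{-1}v_\mu,\qquad w_\mu=\log|y_\mu|.$$
In each frame, $w_\mu$ is single-valued and subharmonic off the marked points. By (2.1), a change of frame multiplies $y_\mu$ by $u^{-\mu(\mathsf h)}$. So
$$v=w_\mu+\tfrac{\mu(\mathsf h)}k\log|\eta(\xi^k)|$$
is a globally defined subharmonic function off the marked points.

The eigenvalues of the residue matrices are $O(\Theta)$. The theory of regular singularities therefore gives $v\le K\log(1/|z|)+O(1)$ at the marked points, with $K=K(\mu,\Theta)$. So $\Delta v$ is a measure on the compact surface with $\Delta v\ge-2\pi K\sum_p\delta_p$. Its total mass is zero, so its total variation is at most $4\pi nK$.

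Let $U$ be one of our discs. By Lemma 5.1, $w_\mu-\kappa$ is bounded in $L^1(\frac12U)$ for suitable constants $\kappa$ depending on $j$. By the sub-mean value inequality and Montel's theorem, a subsequence of the holomorphic maps $e^{-\kappa}y_\mu$ converges locally uniformly there. The $L^1$ bound prevents the limit from vanishing identically. On a smaller disc avoiding its zeros, all derivatives of $w_\mu$ of positive order are bounded. We arrange this simultaneously for $\ell$ linearly independent weights $\mu$.

Write the Iwasawa decomposition as $Y^{-1}=\mathsf k\exp(\phi)\,\mathsf n$, so that $w_\mu=\mu(\phi)$. Let $P=(Y^{-1})^*Y^{-1}=Q\mathsf n$, where $Q=\mathsf n^*\exp(2\phi)$. With $\partial=\partial_z$ we have $P^{-1}\partial P=-(\mathsf f+\sum q_i\mathsf e_i)$, and hence
$$\mathsf n\Big(\mathsf f+\sum q_i\mathsf e_i\Big)\mathsf n^{-1}+(\partial\mathsf n)\mathsf n^{-1}=-Q^{-1}\partial Q.$$
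The left side lies in $\mathsf f+\mathfrak t+\mathfrak n$, and the right side in $-2\partial\phi+\mathfrak n_-$. So both equal $\mathsf f-2\partial\phi$.

By the Drinfeld–Sokolov lemma [DS], a coefficient in $\mathsf f+\mathfrak t+\mathfrak n$ has a unique unipotent gauge transform of the form $\mathsf f+\sum q_i\mathsf e_i$, and the $q_i$ are universal differential polynomials in its entries. Thus our $q_i$ are polynomials in $\partial\phi,\partial^2\phi,\dots$, and are bounded on the smaller disc. (For $PGL_2$, this is the formula for the Schwarzian of a metric used in [KRS].) ∎

### 5.2. A normal form at a node

Fix $p_0=(0,c_0)$. Near a node, in the adjoint representation, our system is
$$\xi Y=A(x,y,p)Y,\qquad\xi=x\partial_x-y\partial_y,$$
on $xy=t$. We extend $A$ holomorphically to a neighborhood of $(0,0,p_0)$.

**Lemma 5.3.** Near $(0,0,p_0)$ there are an invertible holomorphic matrix $\Psi(x,y,p)$, a holomorphic matrix $R(p)$, and a constant diagonal integer matrix $\Lambda$, such that
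$$\Psi(x,y,p)\,x^\Lambda x^{R(p)}$$
is a fundamental solution on each annulus $xy=t\ne0$.

*Proof.* Put $A_0=A(0,0,p_0)$ in Jordan form, with diagonal entries $\nu_a$, and let $\Lambda_a=\lfloor\operatorname{Re}\nu_a\rfloor$. Call a monomial $x^iy^jE_{ab}$ *resonant* if $i-j=\Lambda_a-\Lambda_b$. Since $A_0$ commutes with $\Lambda$, the operator $\mathcal D=\xi-\operatorname{ad}A_0$ preserves the resonant and nonresonant parts of a series.

Its eigenvalues $i-j-\nu_a+\nu_b$ are nonzero on the nonresonant part. Its inverse there is bounded in the Banach algebra norm $\sum\|a_{ij}\|\delta^{i+j}$, independently of $\delta$.

Write $A=A_0+a$. We seek $\Psi=1+\psi$ and $B=A_0+\beta$, with $\psi$ nonresonant and $\beta$ resonant, such that $\xi\Psi=A\Psi-\Psi B$. This equation is
$$\mathcal D\psi+\beta=a+a\psi-\psi\beta.$$
For small $\delta$ and $p$ near $p_0$, the norm of $a$ is small. The contraction principle gives a solution depending holomorphically on $p$.

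On $xy=t$, a resonant monomial equals $x^\Lambda(t^jE_{ab})x^{-\Lambda}$. So $B=x^\Lambda B_1(p)x^{-\Lambda}$, where the series for $B_1$ converges for $|t|<\delta^2$ because $i-j$ is bounded. Since $\xi=x\,d/dx$ on the annulus, we may take $R=B_1-\Lambda$. ∎

### 5.3. Proof of Theorem B(1)

The structure $\mathbb R_{\mathrm{an,exp}}$, generated by restricted analytic functions and the real exponential, is o-minimal [DM]. In an o-minimal structure, a definable map with finite fibers has fibers of bounded cardinality [Dr, Chapter 3].

Let $\mathcal U$ be the set of parameters $p$, in a small closed polydisc about $p_0$, for which $X_s$ is smooth and the oper is unitary. We show that $\mathcal U$ is definable.

Fix a small $\varepsilon$ and remove the necks $|x|,|y|<\varepsilon$. What remains is a topologically trivial family of bordered surfaces with marked points. Take the points $x=\varepsilon$ and $y=\varepsilon$ of each neck as base points, or any base section if there are no nodes. Choose finitely many paths generating the fundamental groupoid of the punctured bordered surface. Transport along these paths is holomorphic in $p$ near $p_0$.

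Add one path across each neck, from $x=\varepsilon$ to $x=t/\varepsilon$, on which $\log x$ is linear and $\arg t\in(-\pi,\pi]$. By van Kampen's theorem, finitely many fixed words in all these paths generate the fundamental group of the punctured fiber. By Lemma 5.3, transport across a neck is a product of matrices holomorphic in $p$, the matrix $t^\Lambda$, and
$$\exp\big(R(p)\log|t|\big)\,\exp\big(iR(p)\arg t\big).\tag{5.1}$$
The second factor in (5.1) is definable, because its argument is bounded.

Monodromy around the neck is conjugate to $\exp(2\pi iR(p))$. So $R(p)$ has real eigenvalues for $p\in\mathcal U$. On the semialgebraic set of complex matrices with real eigenvalues, the matrix exponential is definable from the real exponential, by Jordan decomposition. The monodromy generators are therefore definable functions on the definable set where all $t\neq0$ and all $R(p)$ have real eigenvalues. This set contains $\mathcal U$. Simultaneous conjugacy into $G_c$ is a semialgebraic condition, so $\mathcal U$ is definable.

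The map $p\mapsto(s,\text{residues})$ has finite fibers on $\mathcal U$, by Theorem B(2). These fibers therefore have bounded cardinality. By Lemma 5.2, finitely many such polydiscs contain all the unitary opers of $(X_{s_j},r_j)$ for large $j$. This contradicts the choice of the sequence, and completes the proofs of Theorems B and A. ∎

## 6. Existence of real opers

We prove Theorem C(2). Let $G=PGL_N$ and $D=\emptyset$. A square root of $K_X$ lifts (2.1) to $SL_N$. Each oper is then a flat connection $\nabla_q$ on one fixed bundle $E$ of rank $N$, with trivial flat determinant. We will construct opers that have a flat antilinear automorphism.

Let $p:\Sigma_b\to X$ be the spectral curve $\det(\lambda-\Phi_b)=0$ in $T^*X$, with its tautological form $\lambda$. For generic $b$ the discriminant has simple zeros. We then have the following standard facts [H, BNR].

- The curve $\Sigma_b$ is smooth and connected.
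- The variation $\dot b\mapsto\dot\lambda$ identifies $\mathcal B$ with the holomorphic forms of trace zero on $\Sigma_b$.
- The space $H=\ker\big(p_*:H^1(\Sigma_b,\mathbb R)\to H^1(X,\mathbb R)\big)$ has dimension $2d$ and nondegenerate intersection form.
- The Prym variety is connected. That is, the unitary characters of $H_1(\Sigma_b)$ with trivial norm form the torus $\exp(iH)$.

Shrink $\Omega$ to a small ball about a generic point, on which $b\mapsto\operatorname{Im}[\lambda]\in H$ is a diffeomorphism onto its image. We may assume that each branch point stays in $\frac14U_\nu$, where the $U_\nu$ are fixed small disjoint discs. Put $X'=X\setminus\bigcup\frac12U_\nu$ and $\Sigma'=p^{-1}(X')$. As a covering of $X'$, the surface $\Sigma'$ is independent of $b$.

Write $q=q^0+T\cdot b$, $\nabla=\nabla_q$ and $\hbar=1/T$. Let $M$ be a large integer. Call a quantity *tame* if it is $O(T^C)$, and *negligible* if it is $O(T^{C-M})$, where the exponent $C$ is independent of $M$. These bounds are uniform in $b$ and include derivatives on $X$ up to order five.

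### 6.1. Approximate real structures

We use two classical formal facts about (2.2) [Wa, §§25–26, 29].

- Locally over $X'$, each eigenline of $\Phi_b$ extends uniquely to a $\nabla$-invariant line given by a formal power series in $\hbar$.
- On $U_\nu$, a change of coordinate and a formal gauge transformation split the system into $N-2$ scalar equations and a scalar twist of the Airy system $\hbar Z'=\left(\begin{smallmatrix}0&1\\z&0\end{smallmatrix}\right)Z$.

All coefficients are holomorphic in $z$ and $b$.

The last coordinate defines a quotient line bundle $E\to Q$. It is nonzero on every eigenvector of $\Phi_b$, since $\Phi_b-\mathsf f$ is upper triangular. So the formal eigenlines define a formal splitting $p^*Q\to p^*E$ over $\Sigma'$. In the unscaled frames this is a Laurent series in $\hbar$, and we truncate it at order $M$. We obtain a line bundle $\mathsf L\cong p^*Q$ with $E|_{X'}=p_*\mathsf L$.

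The projections onto the summands are tame, and the off-diagonal part of $\nabla$ is negligible. The diagonal part is a holomorphic connection $d-T\lambda+O(1)$ on $\mathsf L$. The antilinear endomorphisms of $\mathsf L$ form a flat unitary line bundle $\mathsf M=\mathsf L\otimes\bar{\mathsf L}^{-1}$, whose unit vectors are the involutions. Its holonomy is
$$\exp\Big(2iT\operatorname{Im}\oint\lambda+O(1)\Big),\tag{6.1}$$
where the bounded term is continuous in $b$.

On $U_\nu$, truncate the normal form at order $M$. The resulting model connection differs negligibly from $\nabla$. With $\varsigma=e^{2\pi i/3}$, the Airy solutions $y_k=\varsigma^k\operatorname{Ai}(\varsigma^kT^{2/3}z)$ satisfy $y_0+y_1+y_2=0$. So the model has a flat antilinear involution $J_\nu$ that fixes the three corresponding solutions and one nonzero solution of each scalar equation.

Three overlapping sectors cover all directions, and in each of them two of the $y_k$ have full asymptotic expansions with opposite exponentials. There $J_\nu$ is conjugate, by a tame matrix with tame inverse, to complex conjugation followed by a diagonal matrix of unimodular phases. On $|T^{2/3}z|\le1$ the Airy fundamental matrix and its inverse are tame. So $J_\nu$ is tame, and $\nabla J_\nu$ is negligible.

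On the annulus $U_\nu\cap X'$, uniqueness of the formal eigenlines shows that these solutions lie in the summands of $p_*\mathsf L$, up to negligible relative error. Hence $J_\nu$ is given there, up to negligible error, by a unit section $j_\nu$ of $\mathsf M$ with negligible covariant derivative.

It follows that the holonomy of $\mathsf M$ around each boundary circle of $\Sigma'$ differs negligibly from $1$. Its norm is trivial, because $\det E$ is trivial and so the norm of $\mathsf L$ has holonomy $\pm1$. Therefore (6.1) is negligibly close to the torus $\exp(iH)$. Projecting to this torus and lifting, we obtain a continuous map
$$\tau_T:\Omega\to H,\qquad\tau_T(b)=2T\operatorname{Im}[\lambda]+O(1),\tag{6.2}$$
such that the holonomy of $\mathsf M$ differs negligibly from $\exp(i\tau_T(b))$.

Suppose that $\tau_T(b)$ belongs to the lattice $H_{\mathbb Z}=H\cap H^1(\Sigma_b,2\pi\mathbb Z)$. Then $\mathsf M$ has a unit section $j$ on $\Sigma'$ with negligible covariant derivative. On each component of $p^{-1}(U_\nu\cap X')$, the ratio $j/j_\nu$ is a unimodular constant up to negligible error. These components correspond to the blocks of the model.

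Multiply the blocks of $J_\nu$ by those constants, and patch with $j$ by a partition of unity. Replace the resulting antilinear map $J$ by $J(J^2)^{-1/2}$. Finally, multiply it by a unimodular function negligibly close to $1$ to make its determinant constant. We have proved:

**Lemma 6.1.** If $\tau_T(b)\in H_{\mathbb Z}$, then $E$ has a tame antilinear involution $J$ with constant determinant and negligible $\nabla J$. On $X'$ it is diagonal up to negligible error.

### 6.2. The linearized problem

Let $\mathcal A^k$ be the Sobolev space $W^{3-k,2}$ of $k$-forms with values in the traceless endomorphisms of $E$. We claim that there are operators $\mathcal H:\mathcal A^k\to\mathcal A^{k-1}$, $\Pi:\mathcal A^1\to\mathbb C^{2d}$ and $\iota:\mathbb C^{2d}\to\mathcal A^1$, polynomial in $q$ and hence tame, with
$$1=\nabla\mathcal H+\mathcal H\nabla+\iota\Pi,\qquad\Pi\nabla=0.\tag{6.3}$$
The term $\iota\Pi$ is absent in degrees $0$ and $2$.

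To see this, split smoothly the filtration by eigenvalues of $\operatorname{ad}\mathsf h$. Give weight $m+i$ to forms of type $(i,j)$ with values in the $m$-eigenspace. Then $\nabla=D_0+D_1$. Here $D_0=\bar\partial-\operatorname{ad}\mathsf f\,dz$ preserves weight, while $D_1$ has order one, strictly raises weight, and is affine in $q$.

The complex $D_0$ is elliptic. The kernel and cokernel of $\operatorname{ad}\mathsf f\,dz$ are $\bigoplus K_X^{1-d_i}$ and $\bigoplus K_X^{d_i}$. So its cohomology lies in degree one and has dimension $2d$. Hodge theory gives (6.3) for $D_0$, with a weight-preserving homotopy $\mathcal H_0$. Since $D_1\mathcal H_0$ is bounded and nilpotent, the series in the homological perturbation lemma terminate. This proves the claim.

Identify $a\in\mathcal B$ with the closed form $\nabla_{q+a}-\nabla_q$.

**Lemma 6.2.** In the situation of Lemma 6.1, for large $M$ and $T$, the real-linear map $(a,a')\mapsto\Pi(a-Ja'J)$ from $\mathcal B^2$ to $\mathbb C^{2d}$ has a tame inverse.

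*Proof.* Choose real closed forms $\omega_k$ on $\Sigma_b$ that represent a basis of $H$ and vanish over the discs $U_\nu$. They define diagonal endomorphism-valued forms $\hat\omega_k$ on $X$. These are tame, and both $\nabla\hat\omega_k$ and $J\hat\omega_kJ-\hat\omega_k$ are negligible.

Put $\alpha=a-Ja'J$ and $I_k=\int_X\operatorname{tr}(\alpha\wedge\hat\omega_k)$. The form $\nabla\alpha$ is negligible relative to $|(a,a')|$. So (6.3) and Stokes' theorem give
$$|I_k|\le O(T^C)\,|\Pi\alpha|+O(T^{C-M})\,|(a,a')|.$$
On the other hand, write $a=T\cdot\dot b$ and $a'=T\cdot\dot b'$. First-order perturbation of the eigenvalues in (2.2) gives
$$I_k=-T\int_{\Sigma_b}\big(\dot\lambda-\overline{\dot\lambda'}\big)\wedge\omega_k+O(|\dot b|+|\dot b'|).$$
By the Hodge decomposition of $H\otimes\mathbb C$, we have $\max|I_k|\ge cT(|\dot b|+|\dot b'|)$. For large $M$ it follows that $|\Pi\alpha|\ge T^{-C'}|(a,a')|$, with $C'$ independent of $M$. The source and target have equal dimension. ∎

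### 6.3. Proof of Theorem C(2)

Let $\tau_T(b)\in H_{\mathbb Z}$. For $(\psi,a,a')\in\mathcal A^0\times\mathcal B^2$, put
$$\mathcal F(\psi,a,a')=e^{-\psi}\,\nabla_{q+a}\,e^{\psi}-J\,\nabla_{q+a'}\,J\in\mathcal A^1.$$
The value $\mathcal F(0)$ is negligible, and the second derivative of $\mathcal F$ is tame on the unit ball. By (6.3), the derivative of $(\mathcal H\mathcal F,\Pi\mathcal F)$ at $0$ is
$$(\psi,a,a')\mapsto\big(\psi+\mathcal H(a-Ja'J),\ \Pi(a-Ja'J)\big).$$
It has a tame inverse, by Lemma 6.2.

Now fix $M$ large. By the contraction principle, the equations $\mathcal H\mathcal F=\Pi\mathcal F=0$ have a unique solution in a ball of radius $T^{-C}$, with $C$ independent of $M$. This solution is negligible.

At the solution, $\mathcal F=\mathcal H\nabla\mathcal F$ by (6.3). Also $\mathcal F$ is the difference of two flat connections $\nabla+\alpha_1$ and $\nabla+\alpha_2$, with $\alpha_1,\alpha_2$ negligible in $\mathcal A^1$. Flatness gives
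$$\nabla\mathcal F=-\alpha_1\wedge\mathcal F-\mathcal F\wedge\alpha_2.$$
Hence $\|\mathcal F\|\le\frac12\|\mathcal F\|$, so $\mathcal F=0$.

Conjugating this equation by $J$ shows that $(-J\psi J,a',a)$ is also a negligible zero of $\mathcal F$. Uniqueness gives $a=a'$. So $e^\psi J$ is a flat antilinear automorphism of $\nabla_{q+a}$, and the oper $q+a$ is real.

It remains to count. Fix a closed ball inside the image of $b\mapsto\operatorname{Im}[\lambda]$. At least $cT^{2d}$ points $m\in H_{\mathbb Z}$ have $m/(2T)$ in this ball. For each of them, (6.2) and Brouwer's fixed point theorem give $b\in\Omega$ with $\tau_T(b)=m$. The resulting real oper is $q^0+T\cdot\tilde b$, where $\tilde b\in\Omega$ and $2T\operatorname{Im}[\lambda_{\tilde b}]=m+O(1)$. So each real oper arises from a bounded number of lattice points, and we obtain at least $c_\Omega T^{2d}$ distinct real opers. ∎
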